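# Dyson's $T^4$ law in the infinite coupling magnon theory of the Heisenberg ferromagnet of spin $S$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The equations of motion of the infinite coupling magnon theory are decoupled with controlled errors for the simple cubic Heisenberg ferromagnet of any spin $S$. This proves Dyson's expansion of the spontaneous magnetization through the $T^4$ interaction term, with remainder $O(T^{13/3})$. It also proves his expansion of the free energy through $T^5$, with remainder $O(T^{11/2}|\ln T|^3)$. Both estimates are uniform in the magnetic field. The best earlier remainder for the magnetization was $o(T^{5/2})$.

***Introduction:*** At low temperature the quantum Heisenberg ferromagnet is treated as a gas of magnons, by means of the Holstein-Primakoff [1] or the Dyson [2] transformation. The gas is not ideal, because magnons interact and a site holds at most $2S$ of them. Liu and Czycholl [3] imposed this restriction by an infinite on-site coupling, which also reduces the Holstein-Primakoff square root to a finite series (see also [4]). They computed the magnetization from a Hubbard-type decoupling, without an error estimate. Dyson [2] had predicted that the two effects first change the magnetization at order $T^4$, and Hofmann [5] found the next term at order $T^{9/2}$. Neither calculation is a proof.

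Rigorous results at fixed spin have stopped short of the interaction. After the bounds of [6,7], Correggi, Giuliani and Seiringer [8] obtained the leading term of the free energy. Benedikter [9] obtained an interaction term, as an upper bound for $S\to\infty$. Three recent OpenAI preprints prove spontaneous magnetization [10], Bloch's $T^{3/2}$ law [11], and its first lattice correction with remainder $o(T^{5/2})$ [12].

Here we prove that, for every $S$, the spontaneous magnetization is

$$M=S-\zeta(\tfrac32)\theta^{3/2}-\frac{3\pi}{4}\zeta(\tfrac52)\theta^{5/2}-\frac{33\pi^2}{32}\zeta(\tfrac72)\theta^{7/2}-\frac{3\pi Q}{2S}\zeta(\tfrac32)\zeta(\tfrac52)\theta^4+O(\theta^{13/3}),\tag{1}$$

where $\theta=T/(4\pi JS)$, $J$ is the exchange constant, and $Q$ is Dyson's constant (27). We combine a priori bounds with iterated equations of motion, a strategy used for classical spins in [13]. From [10–12] we take three facts, stated as (A)–(C) below.

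***Infinite coupling magnon hamiltonian:*** We set $JS=1$, $\beta=1/T$, $\lambda=1/(2S)$ and $n_x=S-S^z_x$. The coupling $U\sum_x a_x^{\dagger(2S+1)}a_x^{2S+1}$ with $U\to\infty$ leaves the boson states with $n_x\le2S$. On these we use $\psi_x=(1-\lambda n_x)^{1/2}a_x=S_x^+/\sqrt{2S}$. Edges of $\mathbb Z^3$ carry a fixed orientation and are written $e=(x,y)$, $e'=(x',y')$. The hamiltonian $S^{-1}\sum_e(S^2-\mathbf S_x\cdot\mathbf S_y)$, with a field $h$ added, is

$$K=\sum_e\big(n_x+n_y-2\lambda n_xn_y-\psi_x^\dagger\psi_y-\psi_y^\dagger\psi_x\big)+h\sum_xn_x,\tag{2}$$

and

$$[\psi_x,\psi^\dagger_w]=\delta_{xw}(1-2\lambda n_x),\qquad \psi^\dagger\psi=n-\lambda n(n-1).\tag{3}$$

The operators $\psi^{\dagger k}\psi^k$, $k\le 2S$, form a triangular basis for functions of $n$. Hence $n=\psi^\dagger\psi+c\,\psi^{\dagger2}\psi^2+\dots$ is a finite series.

Write $\psi^\dagger(f)=\sum_x f(x)\psi_x^\dagger$ and $\nabla_ef=f(x)-f(y)$. Then $[K,\psi^\dagger(f)]=\psi^\dagger((h-\Delta)f)+2\lambda\sum_e\nabla_ef\,J_e$, with the current

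$$J_e=\psi_y^\dagger n_x-\psi_x^\dagger n_y=\psi_x^\dagger\psi_y^\dagger(\psi_x-\psi_y)+c\,(\psi_x^{\dagger2}\psi_y^\dagger\psi_x^2-\psi_x^\dagger\psi_y^{\dagger2}\psi_y^2)+\dots\tag{4}$$

Let $A(t)=e^{tK}Ae^{-tK}$, let $p_t$ be the kernel of $e^{t\Delta}$, and put $q_t=e^{-ht}p_t$. Integration gives

$$\psi^\dagger(f,t)=\psi^\dagger(q_\sigma*f,t+\sigma)-2\lambda\int_0^\sigma ds\sum_e\nabla_e(q_s*f)\,J_e(t+s).\tag{5}$$

This moves a creator forward in time. Its adjoint moves an annihilator backward.

Let $h>0$, and let $\langle\cdot\rangle_\Lambda$ be the Gibbs state in a cube whose boundary spins are frozen up. Products are time ordered on a circle of length $\beta$, with equal-time factors ordered as written. By Hölder's inequality, correlations of local operators are bounded and Lipschitz in the times, uniformly in $\Lambda$. We average them over translations and let $\Lambda\uparrow\mathbb Z^3$ along a subsequence. The limit $\langle\cdot\rangle$ is translation invariant, and we put $\rho=\langle n_0\rangle$. Equation (5) holds inside $\langle\cdot\rangle$, with a commutator added whenever the moving field passes another one.

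From now on $\beta$ is large and constants depend only on $S$. We use

$$r=\beta^{-3/2},\quad L=\ln\beta,\quad \mu=\beta h,\quad\tau=\beta/8,\quad t_*=\beta\lceil\beta^6\rceil,$$
$$\omega_t=\min(1,\beta^{1/2}t^{-12/25}),\qquad \Xi=L+\min(\beta^{1/7},\mu^{-1/2}).$$

To *send a field round* means to apply (5), or its adjoint, for the time $t_*$. Using either entry of the minimum in $\omega_t$ gives

$$\sum_{1\le m\le t_*/\beta}m^{-1/2}e^{-m\mu}\omega_{m\beta}\le C\Xi,\qquad e^{-ht_*}\omega_{t_*}\le Cr^2\Xi .\tag{6}$$

We also need the standard heat kernel bounds

$$\|\nabla^lp_t\|_\infty\le C(1+t)^{-(3+l)/2},\qquad \sum_w(1+|w|)^m|\nabla^lp_t(w)|\le C(1+t)^{(m-l)/2}.\tag{7}$$

The ideal magnon propagator is $\gamma_t=\sum_{m\beta>t}q_{m\beta-t}$, and the ideal density is $\rho_0=\gamma_0(0)$. The function $\gamma_t$ solves $\partial_t\gamma=(h-\Delta)\gamma$, except that it drops by $\delta_0$ at multiples of $\beta$. For $0\le t\le\beta/2$, reflection symmetry gives $|\nabla\gamma_t(w)|\le C(1+|w|)\|\nabla^2\gamma_t\|_\infty$. With (7) we get

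$$\|\nabla^l\gamma_t\|_\infty\le Cr\beta^{-l/2},\qquad|\nabla\gamma_t(w)|\,|\nabla\gamma_t(w')|\le Cr^3(1+|w|).\tag{8}$$

***Infrared bound:*** Replace each spin by $2S$ spins $\frac12$, called slots, so that $\psi_x=\sqrt\lambda\sum_i\sigma_i^+$ over the slots at $x$. The Gibbs weight is then an average over random stirring [7,14]. Each pair of slots at neighbouring sites is exchanged at rate $\lambda$, and the slots of each site are permuted uniformly at time $\beta\equiv0$. The lines close into cycles $\mathcal C$ with winding numbers $|\mathcal C|$. A cycle is *free* if it avoids the boundary. With $z=e^{-\mu}$,

$$Z=\mathbb E\prod_{\mathcal C\text{ free}}(1+z^{|\mathcal C|}),\qquad Z\langle\sigma_i^-\sigma_{j}^+\rangle_\Lambda=\mathbb E\Big[z^{d(i,j)}\prod_{\mathcal C\text{ free},\ i\notin\mathcal C}(1+z^{|\mathcal C|})\Big].\tag{9}$$

Here $d(i,j)\ge1$ is the number of periods the line from $i$ needs to reach $j$. It is infinite if the line meets the boundary first or never reaches $j$.

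Let $D$ consist of the boundary slots at all times and any finite set of slot-time points. The *pin law* of $D$ weights the stirring by a factor 2 for each cycle avoiding $D$. Those cycles are *obstacles*. All other slots, including those outside $\Lambda$, are *holes*. The following facts hold uniformly in $\Lambda$ and $D$.

**(A)** A given slot-time point lies on an obstacle with probability at most $Cr$ [12, §4.1, "Uniform snapshot sparsity"].

**(B)** Call a hole *good* at a given time if it has a unit flow to infinity, along edges between holes, of size at most $C(1+d)^{-1.99}$ at distance $d$. Otherwise call it *bad*. A given slot-time point is a bad hole with probability at most $C\beta^{-5}$ [12, §4.1, "Imported geometric estimates", items 1 and 3, with $R_0=\beta^{1/10}$].

**(C)** In the unweighted stirring, condition on the paths of a set of lines that form whole cycles. The other lines stir on the remaining slots and are displaced by the jumps of the fixed lines. Let $\Pi$ be their one-period matrix, with lines that meet prescribed pins deleted. Then each minor of $\Pi$ has mean equal to the same minor of $\mathbb E\Pi$ [11, §2, "Exposure disintegration" and "Exterior moments"]. Indeed, $\Pi$ is a limit of products of fixed matrices and independent Bernoulli rank-one perturbations of the identity, and minors are affine in each perturbation.

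The next proof adapts the energy and flow argument of [11].

**Lemma 1.** *We have $\langle n_x\rangle_\Lambda\le Cr$. For $\beta\le t\le t_*$ and $0\le u\le\beta$,*

$$\langle\psi(p_{t/2},u)\,\psi_x^\dagger(0)\rangle\le C\beta^{-1}t^{-12/25}.\tag{10}$$

*Proof.* Pin each slot at time 0 independently with probability $1-z$. Expanding $1+z^{|\mathcal C|}=2z^{|\mathcal C|}+(1-z^{|\mathcal C|})$ exhibits $Z$ as the total weight of a mixture $\mathbf P$ of pin laws, in which the first term marks the obstacles. Only obstacles carry down spins, so (A) bounds the density.

Sum over the set of lines chosen as obstacles and condition on their paths. Let $\Pi$ be as in (C), with only the boundary pinned. The other cycles contribute $\det(1-z\Pi)$ and $\det(1-z\Pi)[(1-z\Pi)^{-1}-1]_{ji}$ to the two formulas in (9). Both expressions are linear combinations of minors. Hence

$$\langle\sigma_i^-\sigma_j^+\rangle_\Lambda=\mathbf E\,(R-1)_{ji},\qquad R=(1-z\mathsf U)^{-1},\quad \mathsf U=\mathbb E\Pi,$$

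where an entry counts as zero unless $i$ and $j$ are holes.

We have $\mathsf U=\mathsf U_{\beta,u}\mathsf U_{u,0}$, where the factors are transition matrices of a walk on the holes, killed at the boundary. They are doubly substochastic, so they contract every $\ell^p$ norm.

For a hole $w=(i,u)$ put $R_w=1+z(\mathsf U_{u,0}R\,\mathsf U_{\beta,u})_{ii}$. This is the discounted number of visits to $w$ by the walk started there. Pinning $w$ changes $\mathsf U$ by rank one and multiplies $\det(1-z\mathsf U)$ by $R_w$. It cannot increase $Z$. So (B), applied with $w$ pinned, gives

$$\mathbf E\,[R_w\mathbf 1(w\text{ is a bad hole})]\le C\beta^{-5}.\tag{11}$$

Let $f$ be $p_{t/4}(\cdot-x)$, lifted to slots and restricted to the interior holes at time 0. Put

$$v=Rf,\quad v_u=\mathsf U_{u,0}v,\quad f_u=\mathsf U_{\beta,u}^{\mathsf T}f,\quad \Upsilon=(f,(R-1)f)=z(f_u,v_u).$$

Let $\mathcal D_u=\lambda\sum(\nabla v_u)^2$, summed over edges between holes. Between obstacle jumps $v_u$ obeys the heat equation on the holes, and the instantaneous steps are contractions. Therefore

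$$\int_0^\beta\mathcal D_u\,du\le\tfrac12\big(\|v\|_2^2-\|\mathsf Uv\|_2^2\big)\le(v,(1-z\mathsf U)v)=\Upsilon+\|f\|_2^2 .$$

At a good hole, $v_u$ equals the pairing of its gradient with the flow in (B). Since $(1+|x|)^{-1.99}\in\ell^{50/33}$, Young's inequality bounds the good part of $(f_u,v_u)$ by $C\|f\|_{25/21}\mathcal D_u^{1/2}$. At a bad hole the Markov property gives $v_u(i)\le\|f\|_1R_{(i,u)}$. Averaging over $u$ and solving for $\Upsilon$ yields

$$\Upsilon\le \frac C\beta\|f\|_{25/21}^2+\|f\|_2^2+\frac C\beta\int_0^\beta du\sum_{i\text{ bad}}f_u(i)R_{(i,u)}.$$

The sum of $f_u(i)$ over all centres $x$ is at most 1. By (11), the mean of the last term, averaged over $x\in\Lambda$, is at most $C\beta^{-5}$. By (7) and $t\le t_*$, all three terms are then $O(\beta^{-1}t^{-12/25})$. This bounds $\langle\psi^\dagger(p_{t/4})\psi(p_{t/4})\rangle$.

Finally, the eigenbasis of $K$ shows that the form $\langle\psi(g,u)\psi^\dagger(g',0)\rangle$ is positive semidefinite, with diagonal convex in $u$. By translation invariance and the Schwarz inequality, the left side of (10) is at most this diagonal at $g=p_{t/4}$. At $u=0$ and $u=\beta$ the diagonal is at most $\langle\psi^\dagger(g)\psi(g)\rangle+\|g\|_2^2$. ∎

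***Gaussian bound:*** Higher correlations are controlled by a time-ordered analogue of Newman's inequality [15]. We use the stable polynomials of [16], which were applied in [10] to equal-time pin events.

**Lemma 2.** *Take a time-ordered product of $k$ annihilators and $k$ creators. Let $G_{il}$ be the expectation in $\Lambda$ of the $i$th annihilator and the $l$th creator alone. The expectation of the product lies between $0$ and $k^k\max_\pi\prod_iG_{i\pi(i)}$, where $\pi$ runs over permutations. Moreover,*

$$\langle\psi_y(t)\psi_x^\dagger(0)\rangle_\Lambda\le p_t(y-x)+Cr\qquad(0\le t\le\beta).\tag{12}$$

*Proof.* All the matrices have nonnegative entries, which gives the lower bound.

A polynomial is *stable* if it has no zero with all variables in the open upper half-plane. Represent slot states by multi-affine polynomials $F(w)$, with $\sigma_i^+=\partial_i$ and $\sigma_i^-=w_i-w_i^2\partial_i$. Their stability is preserved by positive rescaling of a variable, and by convex combinations of the identity and a transposition [16, Theorem 4.20]. Unless the result vanishes identically, stability is also preserved by limits, by derivatives in nonnegative directions, and by setting a variable to zero. By Trotter's formula, $e^{-tK}$ and the on-site symmetrizer preserve it.

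A stable $F$ is affine in $w_i$ with no root in the upper half-plane. This gives $\operatorname{Im}(\sigma_i^+F/F)\le0\le\operatorname{Im}(\sigma_i^-F/F)$. Hence $1+v\psi_x$ and $1-u\psi_x^\dagger$ preserve stability when $\operatorname{Im}u,\operatorname{Im}v>0$.

The trace of an operator is obtained by applying it to $\prod_i(w_i+w_i')$, then applying $\prod_i(\partial_{w_i}+\partial_{w_i'})$, and setting $w=w'=0$. It follows that the time-ordered expectation $\langle\prod_i(1+v_i\psi_i)\prod_l(1-u_l\psi_l^\dagger)\rangle_\Lambda$ is stable in $(u,v)$.

Put $v_i=\alpha_is$ and $u_l=\alpha_l's$ with positive coefficients. The result is an even real-rooted polynomial $\prod_{m=1}^k(1-\nu_ms^2)$ with $\nu_m\ge0$. Here $\sum\nu_m=\sum\alpha_i\alpha_l'G_{il}$, and $\prod\nu_m$ is $\prod\alpha_i\alpha_i'$ times the desired expectation. By duality for the assignment problem, we can arrange $\alpha_i\alpha'_l(G_{il}+\epsilon)\le1$, with equality along one permutation. Then $\prod\nu_m\le(\sum\nu_m/k)^k\le k^k$. Let $\epsilon\downarrow0$.

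For (12), move $\psi_y$ back to time 0 using the Dirichlet heat kernel, which is at most $p_s$. The endpoint term is at most $p_t(y-x)+Cr$, by (3) and Lemma 1. The first part of the present lemma gives

$$|\langle J_{e'}^\dagger(s)\psi_x^\dagger(0)\rangle_\Lambda|\le Cr\sum_{w\in e'}\langle\psi_w(s)\psi^\dagger_x(0)\rangle_\Lambda .$$

Let $m\ge0$ be the largest excess of the left side of (12) over $p_t(y-x)$. Then $m\le Cr+Cr\int_0^\beta(\|p_s\|_\infty+m)\,ds$. Since $r\beta\to0$, we get $m\le Cr$. ∎

A monomial in the fields is *normal* if its times lie in a window of length at most $\beta/2$, with all creators later than all annihilators or, at equal times, to their left. A field is *smooth* if it is smeared with a translate of some $p_s$, $s\ge\beta/16$.

**Lemma 3.** *Let $\mathcal M$ be a normal monomial and $\mathcal Z$ a product of smooth fields at arbitrary times, with $2k$ fields in all. Then $0\le\langle\mathcal M\mathcal Z\rangle\le C_kr^k$. For $t\le t_*$ the bound gains a factor $\omega_t$ in either of two cases:*

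- *one smooth field has profile $p_{t/2}$;*
- *$\mathcal M$ has odd degree and is averaged over translations with weight $p_{t/2}$.*

*Proof.* Apply Lemma 2 and replace the maximum by a sum over pairings. A pair inside $\mathcal M$ has $t\ge\beta/2$ in (12), so it is at most $Cr$. A pair containing a smooth field is at most $Cr$ after smearing.

For the extra factor, select one pair in each pairing: the pair containing the distinguished field, or a pair joining $\mathcal M$ to $\mathcal Z$. Bound the other pairs by (12), average over translations, and pass to the limit. Then apply (10) to the selected pair. ∎

We write $\mathcal O(b)$ for a sum or integral of normal monomials of bounded degree with $\sum|\text{coefficient}|\,r^{\text{degree}/2}\le Cb$.

***Transport of magnon operators:*** For $X=(x_1,\dots,x_k)$ with occupation numbers $n_w\le2S$, define

$$c_X=\prod_w\prod_{0\le i<n_w}(1-i\lambda),\qquad B_X=c_X^{-1}\psi^\dagger_X,\qquad\psi_X^\dagger=\psi_{x_1}^\dagger\cdots\psi_{x_k}^\dagger .$$

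Only $k\le3$ is needed. Let each particle jump to a neighbouring site $w$ at rate $1-\lambda n_w$. This chain is reversible for $c_X$. Let $P_s$ be its transition kernel multiplied by $e^{-khs}$. On symmetric functions $P_s=e^{-s(K_0+V)}$, where $K_0=kh-\sum_i\Delta_i$ and

$$VF(X)=\lambda\sum_{i<j,\ x_i\sim x_j}\big[F(X^{i\to x_j})+F(X^{j\to x_i})-2F(X)\big].$$

Each term is a mixed difference in two particle coordinates. For $f\odot g=f\otimes g+g\otimes f$ we have $V(f\odot g)(x,y)=2\lambda\nabla_ef\,\nabla_eg$. If $\partial_sF_s=K_0F_s$, then

$$\partial_s(P_sF_s)=-P_sVF_s.\tag{13}$$

The chain is the projection to sites of the symmetric exclusion process on slots. Its mean occupation is $m_s=\sum_ip_s(\cdot-x_i)$. Started from a fixed configuration, that process has negatively correlated slot occupations [17, §VIII.1]. Therefore

$$\operatorname{Prob}(\text{two given particles are at }w,w'\text{ at time }s)\le m_s(w)m_s(w').\tag{14}$$

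In particular, a pair spread by $P_\tau$ counts as two smooth fields in Lemma 3. For $k=2$, let $\pi_s(X,e')$ be the $P_s$-weight of occupying the two ends of $e'$. By (14),

$$\sum_{e'}\pi_s(X,e')\le\frac C{(1+s)^{3/2}},\qquad\sum_{e'}\pi_s(X,e')\,|x'|\le C\,\frac{\sqrt{1+s}+|x_1|+|x_2|}{(1+s)^{3/2}}.\tag{15}$$

Let $\Phi_s(X')$ be the symmetrization of $P_s(X,X')/c_{X'}$, extended by zero. We use the standard comparison with independent walks. Apply (13) to $F_{s'}=e^{-(s-s')K_0}F$ with $|F|\le1$. By (7) and (14), the two evolutions of $F$ differ by at most $C\int_0^s(1+s')^{-3/2}(1+s-s')^{-1}ds'$. Configurations with $c_{X'}\ne1$ have weight $O((1+s)^{-3/2})$. Hence

$$\Big\|\Phi_s-\operatorname{Sym}\bigotimes_iq_s(\cdot-x_i)\Big\|_1\le\frac C{1+s},\qquad\|\nabla\Phi_s\|_1\le\frac C{\sqrt{1+s}}.\tag{16}$$

Put $\varphi^e_s=q_s(\cdot-x)-q_s(\cdot-y)$ and $B_e=\psi_x^\dagger\psi_y^\dagger$.

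**Lemma 4.** *Let $0\le\sigma,\sigma'\le\tau$ and $\kappa=(1+\sigma)^{-1/2}+(1+\sigma')^{-1/2}$. The following identities and their adjoints hold in any expectation with no other field in the interior of the stated window. The remainders lie in that window.*

*(a) In $[t-\sigma,t]$: $\ J_e(t)=\mathcal O\big(r^{3/2}(1+\sigma)^{-1/2}\big)$.*

*(b) In $[t,t+\sigma]$: $\ B_X(t)=\sum_{X'}P_\sigma(X,X')B_{X'}(t+\sigma)+\mathcal O(r^{k/2+1}L)$.*

*(c) In $[t,t+\sigma]$, for any site $w$:*
$$B_X(t)=\psi^\dagger(q_\sigma(\cdot-w),t+\sigma)^k+\mathcal O\Big(r^{k/2}\big(1+\textstyle\sum_i|x_i-w|\big)(1+\sigma)^{-1/2}\Big).$$

*(d) In $[t-\sigma,t+\sigma']$: $\ J_e(t)=B_e(t)\,\psi(\varphi^e_\sigma,t-\sigma)+\mathcal O(r^{5/2}L\kappa)$.*

*Proof.* (a) Move $\psi_x-\psi_y$ in (4) backward. Since $\int_0^\sigma\|\nabla\varphi^e_s\|_1ds\le CL$,

$$J_e(t)=B_e(t)\,\psi(\varphi_\sigma^e,t-\sigma)+\mathcal O(r^{5/2}L).\tag{17}$$

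Now use $\|\varphi^e_\sigma\|_1+rL\le C(1+\sigma)^{-1/2}$.

(b) Commute $K$ through the creators and bring each current to the right, using $[J_e,\psi^\dagger(g)]=\nabla_eg\,B_e$. These last commutators produce $V$. For symmetric $\Phi$,

$$\Big[K,\sum_X\Phi\,\psi_X^\dagger\Big]=\sum_X\big((K_0+V)\Phi\big)\psi_X^\dagger+2\lambda k\sum_{X'',e}\big(\Phi(X'',x)-\Phi(X'',y)\big)\psi^\dagger_{X''}J_e ,$$

where $X''$ has $k-1$ entries. Reversibility gives $\partial_s\Phi_s=-(K_0+V)\Phi_s$ wherever $\psi_X^\dagger\ne0$. So only the last sum remains in the $s$-derivative of $\sum\Phi_s\psi_X^\dagger(t+s)$. Apply (a) to it in $[t,t+s]$ and use (16). The remainder has size $r^{k/2+1}\int_0^\sigma(1+s)^{-1}ds$.

(c) Combine (b), (16) and (7).

(d) We apply (c) first to a group of creators and then, in the main term only, to a group of annihilators. In this way all remainders stay normal. With $w=x$, the two quintic monomials in (4) reduce to the same expression and cancel. The higher monomials are $\mathcal O(r^{7/2})$.

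It remains to treat the integral produced by moving $\psi_x-\psi_y$. Up to the factor $-2\lambda$, it is $\int_0^\sigma ds\sum_{e'}\nabla_{e'}\varphi_s^e\,B_e(t)J_{e'}^\dagger(t-s)$. By the adjoint of (17) in $[t-s,t]$, this equals

$$\int_0^\sigma ds\sum_{e',w}\nabla_{e'}\varphi_s^e\;\varphi_s^{e'}(w)\,c_{(x,y,w)}\,B_{(x,y,w)}(t)\,B_{e'}^\dagger(t-s)+\mathcal O(r^{7/2}L^2),$$

where forbidden triples have $c=0$. Apply (c), centred at $x$, for the time $\sigma'$ to the creators and for the time $\sigma-s$ to the annihilators. By (7), the error has size

$$r^{5/2}\int_0^\sigma\frac{ds}{1+s}\Big[(1+\sigma')^{-1/2}+(1+\sigma-s)^{-1/2}\Big]\le Cr^{5/2}L\kappa.$$

The remaining operator does not depend on $e'$ or $w$. Its coefficient $\sum_{e',w}\nabla_{e'}\varphi^e_s\,\varphi_s^{e'}(w)\,c_{(x,y,w)}$ changes sign under the reflection exchanging $x$ and $y$, so it vanishes. ∎

***Controlled decoupling:*** We can now factorize correlations with known errors. For a pair $X$, equation (3) gives

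$$[\psi(g),B_X]=g(x_1)\psi_{x_2}^\dagger+g(x_2)\psi_{x_1}^\dagger+\mathcal O(\|g\|_\infty r^{3/2}).\tag{18}$$

The normalization $c_X$ makes this true also for $x_1=x_2$. Define

$$W_t(X,Y)=\gamma_t(x_1-y_1)\gamma_t(x_2-y_2)+\gamma_t(x_1-y_2)\gamma_t(x_2-y_1).$$

**Lemma 5.** *For $0\le t\le3\tau$ and all sites $x,y$,*

$$\langle\psi_x^\dagger(t)\psi_y(0)\rangle=\gamma_t(x-y)+O(r^2\Xi).\tag{19}$$

*For $0\le t\le\tau$ and allowed pairs $X,Y$,*

$$\langle B_X(t)B_Y^\dagger(0)\rangle=W_t-\int_0^\tau(P_sV)_XW_{t+s}\,ds-\int_0^\tau(P_sV)_YW_{t+s}\,ds+O(r^3\Xi),\tag{20}$$

*where the subscript names the variable acted on.*

*Proof.* For (19), make the creator smooth by Lemma 4(b) with $\sigma=\tau$, at a cost $O(r^2L)$. Send $\psi_y$ round. The commutators add up to $(1-2\lambda\rho)\gamma_t(x-y)+O(r^3)$. The endpoint term is $O(r\omega_{t_*})=O(r^2)$.

Consider the current produced after the time $s$. Let $d(s)$ be the smaller of $\tau$ and the time from this current to the next later field. Apply the adjoint of Lemma 4(a) with $\sigma=d(s)$. Since $\nabla p_s=\nabla p_{s/2}*p_{s/2}$, the resulting odd monomials are averaged over translations with weight $p_{s/2}$. By Lemma 3, the current terms total at most $Cr^2$ times

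$$\int_0^{t_*}e^{-hs}(1+s)^{-1/2}(1+d(s))^{-1/2}\omega_s\,ds\le C\Xi.\tag{21}$$

Here the first period contributes $CL$, and the others are summed by (6).

For (20), move both pairs outward by $\tau$, at a cost $O(r^3L)$. By (14), coincident annihilators now have weight $O(r)$, so their normalization can be dropped at a cost $O(r^3)$. Send one annihilator round. The other three fields count as smooth, so (21) bounds the current terms by $Cr^3\Xi$. The endpoint term is $O(r^3)$.

Evaluating the commutators by (18) and (19) gives $(P_\tau)_X(P_\tau)_YW_{t+2\tau}+O(r^3\Xi)$. Apply (13) in both variables. The term containing both factors $V$ is $O(\|\nabla^2\gamma\|_\infty^2)=O(\beta^{-5})$, by (15). ∎

For a profile $f$ put $\xi_s=\gamma_s(\cdot-x)-\gamma_s(\cdot-y)$ and $\chi_s=\gamma_{t+s}*f$. Since $\xi_0(y)=-\xi_0(x)$, we may define

$$\begin{aligned}T_e(t,f)&=\Big[\xi_0\odot\chi_0-\int_0^\tau P_sV(\xi_s\odot\chi_s)\,ds\Big](x,y)\\&=-\xi_0(x)\nabla_e\chi_0-2\lambda\int_0^\tau ds\sum_{e'}\pi_s(e,e')\,\nabla_{e'}\xi_s\,\nabla_{e'}\chi_s.\end{aligned}\tag{22}$$

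**Lemma 6.** *Let $\tau\le t\le t_*$, $u=t\bmod\beta\ne0$ and $f=p_{t/2}$. Define $\kappa$ from $\sigma=\min(u,\tau)$ and $\sigma'=\min(\beta-u,\tau)$. Then*

$$\langle J_e(u)\psi(f,0)\rangle=T_e(t,f)+O\big(r^3\kappa\,[L\omega_t+\Xi(\beta/t)^{3/2}]\big).$$

*Proof.* Write $\simeq$ for equality up to this error. Every estimate containing $\psi(f,0)$ gains the factor $\omega_t$ of Lemma 3. Put $A=\psi(\varphi_\sigma^e,u-\sigma)$ and $N_s(X)=\langle B_X(u+s)\,A\,\psi(f,0)\rangle$. By Lemma 4(d), the left side is $\simeq N_0(x,y)$.

Move the pair forward by $\tau$ using Lemma 4(b). If $\sigma'<\tau$, the pair meets $\psi(f)$ at $s=\sigma'$. We stop there, commute, and continue. By (18), (19) and $\|f\|_\infty\le Ct^{-3/2}$, the commutator contributes $\simeq\xi_{\sigma'}\odot f$. Thus

$$N_0\simeq P_\tau N_\tau+\mathbf 1(\sigma'<\tau)\,P_{\sigma'}(\xi_{\sigma'}\odot f).$$

In $P_\tau N_\tau$, send $A$ round and treat the currents as in Lemma 5. The profile of $A$ already carries a gradient, so the current terms are at most

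$$Cr^3\omega_t\int_\sigma^{\sigma+t_*}(1+s)^{-1}(1+d(s))^{-1/2}ds\le Cr^3\omega_tL\kappa.$$

Indeed, $A$ passes other fields twice per period, at times $s_0\ge\sigma$. The interval of length $\tau$ after a passage contributes at most $C\min((1+s_0)^{-1/2},\beta^{1/2}/s_0)$, and elsewhere $d(s)=\tau$. The endpoint term is $O(t_*^{-1/2}r^2\omega_t)$. By (18), the commutators give

$$P_\tau N_\tau\simeq P_\tau(\xi_\tau\odot\tilde\chi_\tau),\qquad\tilde\chi_\tau(w)=\langle\psi_w^\dagger(u+\tau)\psi(f,0)\rangle.$$

Set $\tilde\chi_s=\chi_s+q_{\tau-s}*(\tilde\chi_\tau-\chi_\tau)$. It solves the same equation as $\chi_s$, including the drop by $f$ at $s=\sigma'$ when $\sigma'<\tau$. Integrating (13) shows that $N_0(x,y)$ is given by (22) with $\tilde\chi$ in place of $\chi$, up to the allowed error.

Only gradients of $\tilde\chi$ enter (22). To estimate one, send round the difference of two neighbouring creators in $\tilde\chi_\tau$. Up to negligible terms from times beyond $t_*$, the commutators give $(1-2\lambda\rho)\nabla\chi_\tau$, where $\|\chi_\tau\|_\infty\le Cr\omega_t$. The currents give at most $Cr^2\omega_t\int_0^{t_*}\|\nabla^2p_s\|_1ds$, and the endpoint term is $O(t_*^{-1/2}r\omega_t)$. Hence $\|\nabla(\tilde\chi_s-\chi_s)\|_\infty\le Cr^2L\omega_t$. By (8) and (15), the coefficients of these gradients in (22) have total size $O(r/\beta)$. So $\tilde\chi$ may be replaced by $\chi$. ∎

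***Cancellation of the kinematic terms:*** Send the creator round in $\langle\psi_0^\dagger\psi_0\rangle$. By (6) and Lemma 3,

$$\langle\psi_0^\dagger\psi_0\rangle=\rho_0(1-2\lambda\rho)-2\lambda I+O(r^3\Xi),\qquad I=\int_0^{t_*}dt\sum_e\nabla_eq_t\,\langle J_e(t\bmod\beta)\psi_0(0)\rangle.\tag{23}$$

For $t\ge\tau$, write $p_t=p_{t/2}*p_{t/2}$ and use translation invariance to put one factor on $\psi_0$. Lemma 6 then replaces the expectation in $I$ by $T_e(t,\delta_0)$. Since $\int_0^\beta\kappa\,du\le C\beta^{1/2}$, (6) bounds the total error by $Cr^3L\Xi$.

For $t\le\tau$, Lemma 4(d) with $\sigma=t$ and $\sigma'=\tau$ gives

$$\langle J_e(t)\psi_0(0)\rangle=\sum_w\varphi_t^e(w)(1-\lambda\delta_{w0})\langle B_e(t)B^\dagger_{(w,0)}(0)\rangle+O\big(r^3L(1+t)^{-1/2}\big).$$

Insert (20). Both $\|\nabla q_t\|_1$ and $\|\varphi_t^e\|_1$ are $O((1+t)^{-1/2})$, so the remainders contribute $O(r^3L\Xi)$ to $I$. Three groups of terms remain.

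First, by (8), the integral in (20) acting on $Y=(w,0)$ is at most

$$Cr^3\int_0^\tau ds\sum_{e'}\pi_s(Y,e')(1+|x|+|x'|).$$

For $s\ge t$ use (15). For $s\le t$ use $\|\varphi_t^e\|_\infty\le C(1+t)^{-2}$ and reversibility, which gives $\sum_wc_Y\pi_s(Y,e')\le p_s(x')+p_s(y')$. After summing over $w$ and $e$, each range gives at most $Cr^3L/(1+t)$. This group contributes $O(r^3L^2)$ to $I$.

Second, take the other two terms of (20) with the factor 1 from $1-\lambda\delta_{w0}$. They give exactly $T_e(t,\delta_0)$, because $q_t*\gamma_{t+s}=\gamma_s$ in this range.

Third, take the same two terms with the factor $-\lambda\delta_{w0}$. Here $\varphi_t^e(0)=\nabla_eq_t$. By (8) and (15), the integral acting on $X$ contributes $O(r^3L)$. What is left is

$$-2\lambda\int_0^\tau dt\sum_e(\nabla_eq_t)^2\gamma_t(x)\gamma_t(y).$$

The equations for $q_t$ and $\gamma_t$ give

$$\frac d{dt}\sum_w\big(q_t(w)\gamma_t(w)\big)^2=-2\sum_e\big[(\nabla_eq_t)^2\gamma_t(x)\gamma_t(y)-(\nabla_e\gamma_t)^2q_t(x)q_t(y)\big].$$

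The sum on the left is $\rho_0^2$ at $t=0$ and $O(r^3)$ at $t=\tau$. The last term on the right integrates to $O(r^3L)$, by (8). So the third group equals $-\lambda\rho_0^2+O(r^3L)$, and

$$I=-\lambda\rho_0^2+I_1+O(r^3L\Xi),\qquad I_1=\int_0^{t_*}dt\sum_e\nabla_eq_t\,T_e(t,\delta_0).$$

By (3), the left side of (23) is $\rho-\lambda\langle n(n-1)\rangle$. For $S\ge1$ we have $n_0(n_0-1)=(1-\lambda)B_{(0,0)}B_{(0,0)}^\dagger+\mathcal O(r^3)$. Equations (20), (8) and (15) then give $\langle n(n-1)\rangle=2(1-\lambda)\rho_0^2+O(r^3\Xi)$. This holds trivially for $S=\frac12$. Substituting in (23), we find

$$(\rho-\rho_0)(1+2\lambda\rho_0)=-2\lambda I_1+O(r^3L\Xi).\tag{24}$$

All terms of order $T^3$ produced by the occupation constraint have cancelled.

***Two-magnon scattering:*** For an even function $g$ write

$$g[e,e']=g(x-x')-g(x-y')-g(y-x')+g(y-y').$$

We have

$$\int_0^\infty q_t*\gamma_{t+s}\,dt=\sum_{m\ge1}(m\beta-s)q_{m\beta-s}=-\partial_h\gamma_s=:\gamma_s'.$$

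Cutting this integral at $t_*$ changes its second differences by $O(r^3)$. Summing (22) over translations and the three edge directions gives, for one fixed edge $e$ at the origin,

$$I_1=-\tfrac32\gamma_0[e,e]\gamma_0'[e,e]-6\lambda\int_0^\tau ds\sum_{e'}\pi_s(e,e')\,\gamma_s[e,e']\,\gamma_s'[e,e']+O(r^3).$$

Let $\int_k$ denote the average over $[-\pi,\pi]^3$, and put

$$\varepsilon_k=2\sum_{i=1}^3(1-\cos k_i),\qquad\mathcal E=\int_k\frac{\varepsilon_k}{e^{\beta(\varepsilon_k+h)}-1}.$$

Then $\gamma_0[e,e]=\mathcal E/3$ and $\gamma_0'[e,e]=-\partial_h\mathcal E/3$.

By (7), the second differences of $\gamma_s$ and $\gamma'_s$ are $O(\beta^{-5/2})$ and $O(\beta^{-3/2})$. A further difference gains $\beta^{-1/2}$, and an $s$-derivative gains $\beta^{-1}$. For $e'\perp e$, both brackets change sign when $e'$ is reflected in the plane bisecting $e$. Hence

$$\gamma_s[e,e']\gamma_s'[e,e']=-\tfrac19\mathcal E\,\partial_h\mathcal E\;\mathbf 1(e'\parallel e)+O\big(r^3(1+|x'|+\sqrt s)\big).$$

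By (15) the error integrates to $O(r^3L)$. In the main term we may remove the factor $e^{-2hs}$ from $\pi_s$ and extend the integral to infinity. This costs $O(r^3)$, because $|\mathcal E\partial_h\mathcal E|\le C\beta^{-4}e^{-\mu}$. Thus

$$I_1=\tfrac16Q\,\mathcal E\,\partial_h\mathcal E+O(r^3L),\qquad Q=1+4\lambda\Theta,\tag{25}$$

where $\Theta$ is the mean total time that a pair started on $e$ spends on edges parallel to $e$.

The relative coordinate of the pair jumps to each neighbour at rate 2, except that jumps into the origin have rate $2(1-\lambda)$. Let $\hat e_i$ be the unit vectors, and let $\phi(w)$ be the mean time spent at $\pm\hat e_1$ starting from $w$. Then $\phi$ is even and vanishes at infinity. The function $-2\Delta\phi$ is supported on the points $\pm\hat e_i$, where it equals

$$s_i=\delta_{i1}+2\lambda\big(\phi(\hat e_i)-\phi(0)\big).$$

Therefore $\phi(w)=\sum_is_i\int_ke^{ik\cdot w}\cos k_i/\varepsilon_k$. Define

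$$\alpha=6\int_k\frac{\cos k_1}{\varepsilon_k},\qquad\Gamma=\int_k\frac{(\cos k_1-\cos k_2)^2}{\varepsilon_k}.\tag{26}$$

The second integrand is below 1 almost everywhere, so $\Gamma<1$. Harmonicity at the origin gives $\sum_is_i=1$, and hence $\phi(0)=\alpha/6$. The difference $b=\phi(\hat e_1)-\phi(\hat e_2)$ satisfies $b=(1+2\lambda b)\Gamma/2$. Since $\Theta=\phi(\hat e_1)=\phi(0)+2b/3$,

$$Q=1+\frac{\alpha}{3S}+\frac43\,\frac{\Gamma}{2S-\Gamma}.\tag{27}$$

***Magnetization and free energy:*** Let $\mathcal F=-\lim(\beta|\Lambda|)^{-1}\ln\operatorname{Tr}e^{-\beta K}$, which does not depend on the boundary condition. Let $M=S-\partial_h^+\mathcal F$. At $h=0$ this is the spontaneous magnetization. The ideal magnon free energy is $\mathcal F_0=\beta^{-1}\int_k\ln(1-e^{-\beta(\varepsilon_k+h)})$, so that $\rho_0=\partial_h\mathcal F_0$.

**Theorem.** *For every $S\in\{\frac12,1,\frac32,\dots\}$ there are $C$ and $\beta_0$ such that, for all $\beta\ge\beta_0$ and all $h\ge0$,*

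$$\Big|M-S+\rho_0-\frac Q{6S}\,\mathcal E\,\partial_h\mathcal E\Big|\le C\beta^{-9/2}\ln\beta\,\Big(\ln\beta+\min\{\beta^{1/7},(\beta h)^{-1/2}\}\Big),\tag{28}$$

$$\Big|\mathcal F-\mathcal F_0+\frac Q{12S}\,\mathcal E^2\Big|\le C\beta^{-11/2}\ln^3\beta.\tag{29}$$

*Proof.* The free energy is concave in $h$. At every $h>0$ where it is differentiable, $\partial_h\mathcal F=\rho$, and (28) follows from (24) and (25). Such fields are dense, $\partial_h^+\mathcal F$ is right-continuous, and the explicit terms are continuous on $h\ge0$. So (28) holds for all $h\ge0$.

For $\mu\ge5L$ the quantities $\mathcal F$, $\mathcal F_0$ and $\mathcal E^2$ are all $O(\beta^{-6})$. For $\mathcal F$ this follows from $0\le-\beta\mathcal F\le-\ln(1-e^{-\mu})$, since the exchange energy is nonnegative. For smaller fields, integrate (28) from $h$ to $5L/\beta$. The error is at most $C\beta^{-11/2}L\int_0^{5L}(L+\mu^{-1/2})\,d\mu$, which gives (29). ∎

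At $h=0$ the right side of (28) is $O(\beta^{-13/3})$. The standard expansion

$$p_t(0)=(4\pi t)^{-3/2}\Big(1+\frac3{16t}+\frac{33}{512t^2}+O(t^{-3})\Big)$$

gives the three ideal terms of (1). The corresponding expansion of $\partial_tp_t(0)$ gives $\mathcal E=6\pi\zeta(\frac52)\theta^{5/2}$ and $-\partial_h\mathcal E=\frac32\zeta(\frac32)\theta^{3/2}$, each with relative error $O(\theta)$. This proves (1). In the same way (29) becomes

$$-\frac{\mathcal F}{T}=\zeta(\tfrac52)\theta^{3/2}+\frac{3\pi}4\zeta(\tfrac72)\theta^{5/2}+\frac{33\pi^2}{32}\zeta(\tfrac92)\theta^{7/2}+\frac{3\pi Q}{4S}\zeta(\tfrac52)^2\theta^4+O(\theta^{9/2}|\ln\theta|^3).$$

The coefficients are those predicted in [2]. Equation (1) adds two terms to the result of [12], and the last formula adds three to that of [8]. To our knowledge this is the first proof of the magnon interaction term at fixed spin. Up to logarithms, the remainder in (29) has the order of the next term predicted in [5]. The proof relies on the preprints [10–12] through (A)–(C). It does not cover the antiferromagnet or the transition region, which were treated approximately in [3].
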